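\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\Lip{{\rm Lip}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\L{\mathcal L}
\def\E{\mathbb E}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\one{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{On the uniform structure of $L_p$ for $2<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $2<p<\infty$, every Banach space which is uniformly homeomorphic, or just coarsely equivalent, to $L_p[0,1]$ is linearly isomorphic to it. This is deduced from a factorization theorem: if the identity of $L_p$ factors via two coarse Lipschitz maps through a linear operator $R$ between subspaces of $L_p$, then it factors linearly through $R$. We also show that separability cannot be dropped. For an uncountable set $\Gamma$, the spaces $L_p([0,1]^\Gamma)$ and $L_p([0,1]^\Gamma)\oplus\ell_p(\Gamma)$ are Lipschitz isomorphic but not linearly isomorphic. In particular, the Lipschitz structure of a uniformly convex space need not determine its linear structure.
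\end{abstract}
\maketitle

\section*{Introduction}

A number of results in the geometry of Banach spaces assert that a nonlinear factorization of a linear operator can be replaced by a linear one. Johnson, Maurey and Schechtman \cite{JMS} proved this for Lipschitz factorizations through an $L_p$-space of operators with values in a dual space. Albarrac\'{\i}n and Turco \cite{AT} did so for factorizations $T=g\circ R\circ f$ in which $R$ belongs to certain minimal or maximal operator ideals. These results rest on two tools. One is differentiation, which needs Lipschitz maps and a separable domain. The other is a reduction to finite dimensions, which can also handle uniformly continuous maps but detects only local properties. The classification of the spaces $L_p=L_p[0,1]$ shows where both tools stop.

\begin{definition*}
A Banach space $E$ is determined by its uniform (resp.\ Lipschitz) structure if every Banach space which is uniformly homeomorphic (resp.\ Lipschitz isomorphic) to $E$ is linearly isomorphic to $E$.
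\end{definition*}

Using differentiation, Heinrich and Mankiewicz \cite{HM} showed that $L_p$ is determined by its Lipschitz structure for $1<p<\infty$. Enflo \cite{Enf} proved that $L_2$ is determined by its uniform structure. For the other values of $p$, local methods show that a space uniformly homeomorphic to $L_p$ is isomorphic to a complemented subspace of $L_p$ \cite{Rib}. This leaves uncountably many candidates \cite{BRS}, and only some of them have been excluded. The space $\ell_p$ was ruled out by Bourgain \cite{Bou} for $p<2$ and by Gorelik \cite{Gor} for $p>2$, and $\ell_p\oplus\ell_2$ by Kalton and Randrianarivony \cite{KR}. Johnson, Lindenstrauss and Schechtman \cite{JLS} proved that $\ell_p$ is determined by its uniform structure for $1<p<\infty$. Whether the same holds for $L_p$ is a well-known problem (see \cite{JLS}, \cite[Chapter~10]{BL} and \cite{Kal08}). As far as we know, it was open for every $1<p<\infty$ with $p\neq2$.

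Our main purpose is to solve this problem for $p>2$. We prove that {\it $L_p$ is determined by its uniform structure for $2<p<\infty$}, and that coarse equivalence is already enough (Theorem~\ref{thm: uniform}). The result comes from a factorization theorem in which neither differentiability nor maximality is assumed. If $R$ is a linear operator between subspaces of $L_p$ and $id_{L_p}=g\circ R\circ f$ with $f$ and $g$ coarse Lipschitz, then the same identity holds with two linear operators in place of $f$ and $g$ (Theorem~\ref{thm: factorization}).

We also show that the nonseparable situation is the opposite one: $L_p([0,1]^\Gamma)$ is not determined even by its Lipschitz structure when $\Gamma$ is uncountable and $2<p<\infty$ (Theorem~\ref{thm: nonseparable}). Nonseparable spaces which are Lipschitz isomorphic but not isomorphic were found by Aharoni and Lindenstrauss \cite{AL} and by Godefroy and Kalton \cite{GK}. Separable ones were constructed recently by OpenAI \cite{OAI} (see also \cite{Tan}). None of those spaces is reflexive, and ours seem to be the first reflexive examples.

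Section~\ref{Sec: Background} collects the notation and the known results we need. In Section~\ref{Sec: Gaussian} we evaluate a coarse Lipschitz embedding of $L_p$ on Gaussian vectors and record the influences of the Gaussian coordinates in a random measure. We show that this measure is concentrated at every scale, and that the concentration survives a passage to weak limits. The first step compares a local resampling with a small global noise, as in the metric $X_p$ inequalities of Naor and Schechtman \cite{NS}; for the use of Gaussian smoothing in the linearization of Lipschitz maps, see \cite{HN}. The second step exploits the same gap between $N^{1/2}$ and $N^{1/p}$ as \cite{KR}, through a new inequality on product spaces (Lemma~\ref{lemma: product}).

In Section~\ref{Sec: Copies} we build a linear copy of $L_p$ from the atoms of the limit measure. This part adapts the square function technique of Johnson, Maurey, Schechtman and Tzafriri \cite[Section~9]{JMST} and the use of random measures in \cite{Kal78}. The main theorems are deduced in Section~\ref{Sec: Uniform}, where we also see that the factorization theorem is false for $p<2$. We do not settle the uniform classification of $L_p$ for $1<p<2$. Section~\ref{Sec: Nonseparable}, which is independent of Sections~\ref{Sec: Gaussian}--\ref{Sec: Uniform}, contains the nonseparable example.

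Our general references are \cite{BL} for nonlinear geometry and \cite{LT} for the linear theory of $L_p$.

\section{Notation and background}\label{Sec: Background}

All Banach spaces are real and all subspaces are closed. We write $\L(E,F)$ for the space of bounded linear operators. Unless we say otherwise,
$$
2<p<\infty\qquad\text{and}\qquad r=p/2 .
$$
The symbol $C_p$ stands for a constant that depends only on $p$, and $\kappa_p$ is the $L_p$-norm of a standard Gaussian variable.

A map $f\colon E\to F$ is {\it coarse Lipschitz} if there are $D,b\geq0$ such that $\|f(x)-f(y)\|\leq D\|x-y\|+b$ for all $x,y$. It is a {\it coarse Lipschitz embedding} if moreover $\|f(x)-f(y)\|\geq D'\|x-y\|-b'$ for some $D'>0$ and $b'\geq0$. The spaces $E$ and $F$ are {\it coarsely equivalent} if there are coarse Lipschitz maps $f\colon E\to F$ and $g\colon F\to E$ such that $g\circ f$ and $f\circ g$ are at bounded distance from the identity maps. In that case $f$ and $g$ are coarse Lipschitz embeddings. Uniformly continuous maps between Banach spaces are coarse Lipschitz \cite[Proposition~1.11]{BL}, so uniformly homeomorphic spaces are coarsely equivalent.

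Let $\Delta=\{0,1\}^\N$ with its usual probability measure $|\cdot|$. We denote by $\D_n$ the partition of $\Delta$ into the $2^n$ cylinders of length $n$, and put $\D=\bigcup_{n\geq0}\D_n$. The Haar functions $(h_J)_{J\in\D}$, with $|h_J|=\one_J$, span a space isomorphic to $L_p$. By Paley's inequality (see \cite[Section~2.c]{LT}), $\|\sum c_Jh_J\|_p$ is equivalent to $\|(\sum c_J^2\one_J)^{1/2}\|_p$.

Let $g$ and $g'$ be independent standard Gaussian vectors in $\R^d$. For $0<s<1$, put $g^s=\sqrt{1-s^2}\,g+sg'$. The Ornstein--Uhlenbeck operator is $P_s\varphi(g)=\E'\varphi(g^s)$, where $\E'$ integrates in $g'$. If $\varphi$ is $p$-integrable, then $P_s\varphi$ is smooth and
$$
\partial_iP_s\varphi(g)=s^{-1}\sqrt{1-s^2}\;\E'\big[g_i'\,\varphi(g^s)\big].
$$
By Bessel's inequality, for every $t\in\R$,
\begin{equation}\label{eq: bessel}
|\nabla P_s\varphi(g)|\leq s^{-1}\big(\E'|\varphi(g^s)-t|^p\big)^{1/p}.
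\end{equation}
We also have $\partial_iP_sP_s\varphi=\sqrt{1-s^2}\,P_s\partial_iP_s\varphi$. Nelson's theorem \cite{Nel} says that $P_s$ is a contraction from $L_p$ to $L_{\tilde p}$ of the Gaussian measure, where $\tilde p=1+(p-1)/(1-s^2)>p$. For smooth $\psi$, the Maurey--Pisier inequality \cite[Theorem~2.2]{Pis} gives
\begin{equation}\label{eq: MP}
\E|\psi(g)-\psi(g')|^p\leq C_p\,\E|\nabla\psi(g)|^p .
\end{equation}
None of these constants depends on $d$.

We will need Rosenthal's inequality \cite{Ros} for independent variables $\xi_i\geq0$,
\begin{equation}\label{eq: Ros}
\E\Big(\sum\xi_i\Big)^r\leq C_p\Big(\sum\E\xi_i^r+\Big(\sum\E\xi_i\Big)^r\Big),
\end{equation}
and Burkholder's martingale version of it \cite{Bur}. The latter states that, for martingale differences $(d_j)$ adapted to a filtration $(\mathcal G_j)$,
\begin{equation}\label{eq: Bur}
\Big\|\sum d_j\Big\|_p\approx\Big\|\sum\E(d_j^2\mid\mathcal G_{j-1})\Big\|_r^{1/2}+\Big(\sum\|d_j\|_p^p\Big)^{1/p}
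\end{equation}
with constants depending only on $p$. Finally, we state three structural results.

\begin{theorem}[\cite{Rib}, \cite{JMS}, \cite{LP}]\label{thm: Ribe}
A Banach space which is coarsely equivalent to $L_p$ is a separable $\L_p$-space. Hence it is isomorphic to a complemented subspace of $L_p$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~9.1]{JMST}}]\label{thm: JMST}
Every subspace of $L_p$ which is isomorphic to $L_p$ contains a further subspace which is isomorphic to $L_p$ and complemented in $L_p$.
\end{theorem}

\begin{theorem}[\cite{Ros}]\label{thm: Rosenthal}
Let $(\xi_\gamma)$ be independent, identically distributed, symmetric, three-valued random variables with $\|\xi_\gamma\|_p=1$ and $\|\xi_\gamma\|_2=\lambda$. The orthogonal projection onto their span has $L_p$-norm at most $C_p$, and $\|\sum x_\gamma\xi_\gamma\|_p$ is $C_p$-equivalent to $\max\{\|x\|_p,\lambda\|x\|_2\}$.
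\end{theorem}

\section{About coarse Lipschitz images of Gaussian vectors}\label{Sec: Gaussian}

In this section and the next one, $W$ is a subspace of $L_p$ and $\Omega_0=[0,1/2]$. The set $\Omega_0$ will allow us to treat an operator by means of its graph. The following notion connects the nonlinear and the linear parts of the proof.

\begin{definition}\label{def: system}
A localized system in $W$ is a sequence of finite families $(w_{k,i},t_{k,i})_i$ in $W\times\Delta$, $k\in\N$, such that the functions
$$
\nu_k(B)=\sum_{i\,:\;t_{k,i}\in B}w_{k,i}^2\in L_r\qquad(B\subset\Delta)
$$
have the following properties.
\begin{enumerate}[\upshape (i)]
\item $\sup_k\|\nu_k(\Delta)\|_r<\infty$.
\item For every clopen set $B$, the sequence $\nu_k(B)$ has a weak limit $\nu(B)$ in $L_r$.
\item There is $c>0$ such that $\sum_{I\in\B}\int_{\Omega_0}\nu(I)^r\geq c$ for every $n\geq1$ and every $\B\subset\D_n$ with at least $2^{n-1}$ elements.
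\end{enumerate}
\end{definition}

The model is given by the successive generations of the Haar system, for which $\nu(B)$ is the indicator function of $B$.

Suppose that $f\colon L_p\to W$ is coarse Lipschitz and that $x\mapsto\one_{\Omega_0}f(x)$ is a coarse Lipschitz embedding. We will produce a localized system from $f$. The space $X=L_p(\Delta;\ell_2)$ embeds isometrically in $L_p$, and we restrict $f$ to it. After composing with a countably valued Borel map $X\to X$ which moves each point by at most $1$, we may suppose that $f$ is Borel and countably valued. After multiplying $f$ by a constant, there are $D$ and $\ep$ such that
\begin{equation}\label{eq: coarse}
\|x-y\|-\ep\leq\|\one_{\Omega_0}(f(x)-f(y))\|_p\leq\|f(x)-f(y)\|_p\leq D\|x-y\|+\ep
\end{equation}
for all $x,y\in X$. Replacing $f$ by $tf(\cdot/t)$, we can make $\ep$ as small as we wish without changing $D$. We will choose $s\in(0,1)$ and then $N\in\N$, both depending only on $p$ and $D$, and we will take
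\begin{equation}\label{eq: eps}
\ep\leq\min\{s,N^{-1/2}\}.
\end{equation}

Let $g=(g_J)_{J\in\D}$ be independent standard Gaussian variables, and let $(e_m)$ be the canonical basis of $\ell_2$. For an $N$-tuple of positive integers $M=(m_1<\dots<m_N)$, define
$$
Z_M(g)=\frac1{\sqrt N}\sum_{m\in M}\sum_{J\in\D_m}g_J\,\one_J\,e_m\in X .
$$
For each $t\in\Delta$, the quantity $|Z_M(g)(t)|^2$ is the average of $N$ squares of standard Gaussian variables. Hence
\begin{equation}\label{eq: Z}
1\leq\E|Z_M(g)(t)|^p\leq\kappa_p^p .
\end{equation}
We put
$$
\Phi_M=f\circ Z_M,\qquad\Psi_M=P_sP_s\Phi_M .
$$
These are $W$-valued functions of finitely many coordinates of $g$. We also regard them as scalar functions of $(g,\omega)$ with $\omega\in[0,1]$. We write $\tn{\cdot}$ for the $L_p$-norm with respect to $\omega$ and all the random variables involved, and $\tn{\cdot}_0$ for the same expression with $\omega$ restricted to $\Omega_0$. Gradients are taken in $g$ and measured in the Euclidean norm. Let $K=2D\kappa_p+1$.

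\begin{lemma}\label{lemma: estimates}
If \eqref{eq: eps} holds, then
\begin{enumerate}[\upshape (a)]
\item $\tn{\Phi_M-\Psi_M}\leq2Ks$,
\item $\tn{\nabla\Psi_M}\leq\tn{\nabla P_s\Phi_M}\leq K$,
\item $\tn{\nabla(\Psi_M-\Psi_{M'})}\leq Ks^{-1}N^{-1/2}$ whenever $M$ and $M'$ differ in one entry.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $Z_M(g^s)-Z_M(g)$ is distributed as $\sigma Z_M(g)$ for some $\sigma\leq2s$. By \eqref{eq: coarse} and \eqref{eq: Z},
$$
\tn{\Phi_M(g^s)-\Phi_M(g)}\leq2D\kappa_ps+\ep\leq Ks .
$$
Thus $\tn{\Phi_M-P_s\Phi_M}\leq Ks$, and (a) follows because $P_s$ is a contraction. The same estimate and \eqref{eq: bessel}, with $t=\Phi_M(g,\omega)$, give the second inequality in (b). The first one holds because $|\nabla\Psi_M|\leq P_s|\nabla P_s\Phi_M|$.

If $M$ and $M'$ differ in one entry, then $(\E\|Z_M-Z_{M'}\|^p)^{1/p}\leq2\kappa_pN^{-1/2}$. So $\tn{\Phi_M-\Phi_{M'}}\leq KN^{-1/2}$, and (c) follows from \eqref{eq: bessel} with $t=0$.
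\end{proof}

For a clopen set $B\subset\Delta$, let $\nabla_B$ be the gradient with respect to the coordinates $g_J$ with $J\subset B$. Define
$$
\nu_M(B)(\omega)=\E|\nabla_B\Psi_M(g,\omega)|^2 .
$$
This is additive on the algebra generated by $\D_{m_1}$, and $\|\nu_M(\Delta)\|_r\leq K^2$ by Lemma~\ref{lemma: estimates}(b). The next result gives condition (iii) of Definition~\ref{def: system} before any limit is taken. It is important that its constants do not depend on $N$.

\begin{prop}\label{prop: influences}
There are $s\in(0,1)$ and $c_1>0$, depending only on $p$ and $D$, with the following property.  If \eqref{eq: eps} holds, $1\leq n\leq m_1$ and $\B\subset\D_n$ has at least $2^{n-1}$ elements, then
$$
\sum_{I\in\B}\int_{\Omega_0}\nu_M(I)^r\geq c_1 .
$$
\end{prop}

\begin{proof}
We omit the index $M$. Let $0<\delta<1$. Select each $I\in\B$ independently with probability $\delta$, and let $A$ be the union of the selected cylinders. Then $\E|A|\geq\delta/2$. Let $g^A$ be obtained from $g$ by replacing the coordinates $g_J$, $J\subset A$, with independent copies $g_J'$. We have $Z(g)-Z(g^A)=\one_AZ(g-g')$, so \eqref{eq: Z} gives $\E\|Z(g)-Z(g^A)\|^p\geq\delta/2$. By \eqref{eq: coarse} and Lemma~\ref{lemma: estimates}(a),
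\begin{equation}\label{eq: lower}
(\delta/2)^{1/p}\leq\tn{\Psi(g)-\Psi(g^A)}_0+5Ks .
\end{equation}

Put $\Sigma=\sum_{I\in\B}\tn{\nabla_I\Psi}_0^p$. First apply \eqref{eq: MP} in the resampled coordinates, with $A$, $\omega$ and the other coordinates fixed. Then apply \eqref{eq: Ros} to the random sum $|\nabla_A\Psi|^2=\sum_{I\in\B,\,I\subset A}|\nabla_I\Psi|^2$, with $g$ and $\omega$ fixed. Together with Lemma~\ref{lemma: estimates}(b), this gives
\begin{equation}\label{eq: upper}
\tn{\Psi(g)-\Psi(g^A)}_0^p\leq C_p\big(\delta\Sigma+\delta^rK^p\big).
\end{equation}
Since $r>1$, we can choose $\delta$ so that $C_p\delta^{r-1}K^p\leq2^{-p-2}$. Next we choose $s$ so that $5Ks\leq\frac12(\delta/2)^{1/p}$. Then \eqref{eq: lower} and \eqref{eq: upper} yield $2^{-p-1}\delta\leq C_p\delta\Sigma+2^{-p-2}\delta$, that is, $\Sigma\geq2^{-p-2}/C_p$.

It remains to pass from $p$-th moments to second moments. We have $|\nabla_I\Psi|\leq P_s|\nabla_IP_s\Phi|$. So for almost every $\omega$, Nelson's theorem bounds the $\tilde p$-th moment norm of $|\nabla_I\Psi|$ by $(\E|\nabla_IP_s\Phi|^p)^{1/p}$. Define $\theta\in(0,1)$ by $1/p=\theta/2+(1-\theta)/\tilde p$. H\"older's inequality gives
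$$
\E|\nabla_I\Psi|^p\leq\nu(I)^{r\theta}\big(\E|\nabla_IP_s\Phi|^p\big)^{1-\theta}.
$$
Now sum over $I\in\B$, integrate over $\Omega_0$ and use H\"older's inequality again. Since $\sum_I|\nabla_IP_s\Phi|^p\leq|\nabla P_s\Phi|^p$, we get
$$
\Sigma\leq\Big(\sum_{I\in\B}\int_{\Omega_0}\nu(I)^r\Big)^\theta K^{p(1-\theta)},
$$
and the result follows.
\end{proof}

The functions $\nu_M(I)$ could still tend weakly to zero as $M$ goes to infinity. The following inequality will prevent this. Its point is that the constant in front of the sum does not depend on $N$.

\begin{lemma}\label{lemma: product}
For each $N$ there is a constant $\Lambda=\Lambda(N,p)$ such that every function $u\geq0$ on a product of $N$ finite probability spaces satisfies
$$
\E u^p\leq2^{p+1}\sum_{k=1}^N\E|u-\E_ku|^p+\Lambda\,(\E u)^p .
$$
Here $\E_k$ averages over the $k$-th coordinate.
\end{lemma}

\begin{proof}
Let $u_k=\E_{k+1}\cdots\E_Nu$, so that $u_N=u$ and $u_0=\E u$. Put $R_N=1$ and $R_{k-1}=4NR_k^p$. Since $u\leq R_Nu_N$, the sets
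$$
A_k=\{R_{k-1}u_{k-1}<u\leq R_ku_k\},\qquad1\leq k\leq N,
$$
cover $\{u>R_0u_0\}$. At each point either $u\leq2|u-\E_ku|$ or $u\leq2\E_ku$. Hence
$$
u^p\leq2^p|u-\E_ku|^p+2u^{p-1}\E_ku .
$$
The set $A_k$ is contained in $A_k'=\{R_{k-1}u_{k-1}<R_ku_k\}$, which depends only on the first $k$ coordinates. The conditional expectation of $\E_ku$ given those coordinates is $u_{k-1}$. Therefore
$$
\E\big[\one_{A_k}u^{p-1}\E_ku\big]\leq R_k^{p-1}\E\big[\one_{A_k'}u_k^{p-1}u_{k-1}\big]\leq\frac{R_k^p}{R_{k-1}}\,\E u_k^p\leq\frac1{4N}\,\E u^p .
$$
Summing over $k$, we obtain
$$
\E u^p\leq R_0^p(\E u)^p+2^p\sum_{k=1}^N\E|u-\E_ku|^p+\tfrac12\,\E u^p .
$$
So we may take $\Lambda=2R_0^p$.
\end{proof}

We can now prove the main result of the section.

\begin{theorem}\label{thm: system}
Let $f\colon L_p\to W$ be a coarse Lipschitz map such that $\one_{\Omega_0}f$ is a coarse Lipschitz embedding. Then there is a localized system in $W$.
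\end{theorem}

\begin{proof}
Take $s$ and $c_1$ from Proposition~\ref{prop: influences}. Since $p>2$, we can fix $N$ such that
\begin{equation}\label{eq: N}
2^{p+1}N\big(Ks^{-1}N^{-1/2}\big)^p\leq c_1/2 .
\end{equation}
Then we rescale $f$ so that \eqref{eq: eps} holds. Fix a free ultrafilter $\mathcal U$ on $\N$. For a clopen set $B$, let
$$
\nu(B)=\lim_{m_1,\mathcal U}\cdots\lim_{m_N,\mathcal U}\nu_M(B),
$$
where the limits are taken in the weak topology of the reflexive space $L_r$.

Let us check condition (iii). Fix $\B\subset\D_n$ with at least $2^{n-1}$ elements, and fix $\eta>0$. We claim that there are finitely supported probability measures $\pi_1,\dots,\pi_N$ on $\{n,n+1,\dots\}$, each supported to the right of the previous one, such that $\pi=\pi_1\otimes\dots\otimes\pi_N$ satisfies
\begin{equation}\label{eq: Mazur}
\|\E_\pi\nu_M(I)-\nu(I)\|_r\leq\eta\qquad(I\in\B).
\end{equation}
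Indeed, suppose that $\pi_1,\dots,\pi_{k-1}$ have been chosen. Take the limits in $m_{k+1},\dots,m_N$ and average over $m_1,\dots,m_{k-1}$. This gives a sequence in $(L_r)^{\B}$ indexed by $m_k$. By Mazur's theorem, some convex combination $\pi_k$ of its late terms is within $\eta/N$ of its weak limit along $\mathcal U$. Adding the $N$ errors proves the claim.

For fixed $I$ and $\omega$, the number $\nu_M(I)(\omega)^{1/2}$ is a seminorm of $\Psi_M(\cdot,\omega)$. So if $M$ and $M'$ in the support of $\pi$ differ in one entry, Lemma~\ref{lemma: estimates}(c) gives
$$
\sum_{I\in\B}\int_0^1\big|\nu_M(I)^{1/2}-\nu_{M'}(I)^{1/2}\big|^p\leq\tn{\nabla(\Psi_M-\Psi_{M'})}^p\leq\big(Ks^{-1}N^{-1/2}\big)^p .
$$
Apply Lemma~\ref{lemma: product} to $u(M)=\nu_M(I)(\omega)^{1/2}$ and the measure $\pi$, sum over $I\in\B$ and integrate over $\Omega_0$. By Proposition~\ref{prop: influences}, \eqref{eq: N} and Jensen's inequality,
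$$
c_1\leq\frac{c_1}2+\Lambda\sum_{I\in\B}\int_{\Omega_0}\big(\E_\pi\nu_M(I)\big)^r .
$$
Letting $\eta\to0$ in \eqref{eq: Mazur}, we obtain (iii) with $c=c_1/(2\Lambda)$.

There are countably many clopen sets, and the weak topology of $L_r$ is metrizable on bounded sets. Hence there is a sequence of $N$-tuples $M_k$, with $\min M_k\to\infty$, such that $\nu_{M_k}(B)\to\nu(B)$ weakly for every clopen set $B$.

Finally, we write $\nu_M$ as a sum of squares of elements of $W$. Each $\partial_J\Psi_M$ is a $p$-integrable $W$-valued function of $g$. Let $(H_j)$ be the orthonormal basis of Hermite polynomials in the variables on which $\Psi_M$ depends. Put $w_{J,j}=\E[H_j\,\partial_J\Psi_M]\in W$, and attach to this vector any point $t_{J,j}\in J$. By Parseval's identity,
$$
\nu_M(B)=\sum_{t_{J,j}\in B}w_{J,j}^2
$$
for every $B$ in the algebra generated by $\D_{m_1}$. For $M=M_k$, we keep finitely many of these terms, chosen so that the sum of the omitted squares has $L_r$-norm at most $1/k$. The resulting families form a localized system.
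\end{proof}

\section{Square functions and copies of $L_p$}\label{Sec: Copies}

Throughout this section we fix a localized system in $W$. We will pass to subsequences freely.

For almost every $\omega$, the map $B\mapsto\nu(B)(\omega)$ is nonnegative and finitely additive on the clopen sets. By compactness, it extends to a finite Borel measure $\nu_\omega$ on $\Delta$. For a Borel set $B$, we write $\nu(B)$ for the measurable function $\omega\mapsto\nu_\omega(B)$. Define finite measures on $\Delta$ by
$$
\mu_k(B)=\int_0^1\nu_k(B)\,\nu_k(\Delta)^{r-1}.
$$
By (i), we may suppose that $\mu_k(B)\to\mu(B)$ for all clopen sets $B$, where $\mu$ is a finite Borel measure.

H\"older's inequality gives $\|\int h\,d\nu_k\|_r^r\leq\int h^r\,d\mu_k$ for $h\geq0$. By the weak lower semicontinuity of the norm,
\begin{equation}\label{eq: control}
\int_0^1\Big(\int_\Delta h\,d\nu_\omega\Big)^rd\omega\leq\int_\Delta h^r\,d\mu
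\end{equation}
for every locally constant $h\geq0$. This extends to lower semicontinuous $h\geq0$ by monotone convergence, and then to all Borel $h\geq0$ by the regularity of $\mu$.

Condition (iii) forces the measures $\nu_\omega$ to have atoms whose position varies with $\omega$.

\begin{lemma}\label{lemma: atoms}
There are measurable maps $a\colon[0,1]\to[0,\infty)$ and $\tau\colon[0,1]\to\Delta$ such that $a$ vanishes outside $\Omega_0$, $\nu_\omega(\{\tau(\omega)\})\geq a(\omega)$ almost everywhere, and the measure
$$
\alpha(B)=\int_{\{\tau\in B\}}a^r
$$
is nonzero, has no atoms and satisfies $\alpha\leq\mu$.
\end{lemma}

\begin{proof}
Let $S$ be the countable set of atoms of $\mu$. For $\omega\in\Omega_0$, put
$$
a(\omega)=\max_{t\notin S}\nu_\omega(\{t\})=\lim_n\max_{I\in\D_n}\nu_\omega(I\setminus S),
$$
and put $a=0$ elsewhere. If $a(\omega)>0$, let $\tau(\omega)$ be the lexicographically first of the finitely many points at which the maximum is attained. Otherwise let $\tau(\omega)$ be a fixed point of $\Delta$. The function $a$ is measurable. So is $\tau$, because the same limit formula detects whether a given cylinder contains a maximizing point. We have $a\one_{\{\tau\in B\}}\leq\nu(B)$, so $\alpha\leq\mu$ by \eqref{eq: control}. Since $\alpha(S)=0$, the measure $\alpha$ has no atoms.

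Suppose that $a=0$ almost everywhere. Choose a finite set $S_0\subset S$ with $\mu(S\setminus S_0)<c$. For large $n$, at least $2^{n-1}$ elements of $\D_n$ miss $S_0$. So (iii) gives
$$
c\leq\int_{\Omega_0}\sum_{I\in\D_n}\nu_\omega(I\setminus S_0)^r\,d\omega .
$$
Since $r>1$, the integrand decreases, as $n\to\infty$, to $\sum_{t\notin S_0}\nu_\omega(\{t\})^r$. This sum is at most $\nu_\omega(S\setminus S_0)^r$, because $a(\omega)=0$. Dominated convergence and \eqref{eq: control} now give $c\leq\mu(S\setminus S_0)$, a contradiction.
\end{proof}

Next we replace the sums of squares by squares of single vectors. Let $\Pi_l$, $l\geq1$, be the conditional expectation onto the algebra generated by the dyadic intervals of $[0,1]$ of length $2^{-l}$.

\begin{lemma}\label{lemma: vector}
Let $B\subset\Delta$ be a Borel set, $l\in\N$ and $\eta>0$. There is $w\in W$ such that $\Pi_lw=0$, $\|w\|_p^p\leq2\kappa_p^p\,\mu(B)+\eta$ and
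$$
\tfrac12\,\Pi_l\big(a\one_{\{\tau\in B\}}\big)-\eta\leq\Pi_l(w^2)\leq\Pi_l\nu(B)+\eta .
$$
\end{lemma}

\begin{proof}
By \eqref{eq: control}, the functions $\nu(B)$ and $a\one_{\{\tau\in B\}}$ change by at most $\mu(B\triangle B')^{1/r}$ in $L_r$ when $B$ is replaced by $B'$. As $\Pi_l$ is bounded from $L_r$ to $L_\infty$, we may suppose that $B$ is clopen.

Let $H_k$ be the Euclidean space with canonical basis $\{e_i:t_{k,i}\in B\}$, and define $U_k\colon H_k\to W$ by $U_ke_i=w_{k,i}$. As an operator into $L_2$, the square of the Hilbert--Schmidt norm of $U_k$ is at most $b=\sup_k\|\nu_k(\Delta)\|_r$. Fix $\zeta>0$. At most $b/\zeta^2$ singular values of $U_k$ exceed $\zeta$. So there is a subspace $H_k^0\subset H_k$, of codimension at most $d=2^l+b/\zeta^2$, such that
$$
\Pi_lU_kx=0\quad\text{and}\quad\|U_kx\|_2\leq\zeta|x|\qquad(x\in H_k^0).
$$
Let $Q_k$ be the orthogonal projection onto $H_k^0$. Put $u_k(\omega)=(w_{k,i}(\omega))_i\in H_k$ and $v_k=|Q_ku_k|^2$. Then $v_k\leq|u_k|^2=\nu_k(B)$.

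We show that passing to $H_k^0$ does not destroy the atoms. The formula
$$
\beta_k(B')=\sum_{t_{k,i}\in B\cap B'}|e_i-Q_ke_i|^2
$$
defines a measure on $\Delta$ of total mass at most $d$. Let $I\subset B$ be a cylinder, and let $Q^I$ be the coordinate projection of $H_k$ onto the indices with $t_{k,i}\in I$. The Hilbert--Schmidt norm of $Q^I(id-Q_k)$ is $\beta_k(I)^{1/2}$. Hence
$$
\nu_k(I)=|Q^Iu_k|^2\leq2v_k+2\beta_k(I)\,\nu_k(B).
$$
Along a subsequence, $v_k$ converges weakly in $L_r$ to some $v\leq\nu(B)$, and $\beta_k$ converges on clopen sets to a finite measure $\beta$. So, almost everywhere,
$$
\nu(I)\leq2v+2\beta(I)\,\nu(B)\qquad\text{for all cylinders }I\subset B .
$$
If $\tau(\omega)\in B$, we let $I$ shrink to $\tau(\omega)$ and get $a(\omega)\leq2v(\omega)+2\beta(\{\tau(\omega)\})\,\nu_\omega(B)$. The atoms of $\beta$ form a countable set, which is $\alpha$-null. Thus the last term vanishes almost everywhere on $\{a>0\}$, and
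$$
\tfrac12\,a\one_{\{\tau\in B\}}\leq v\leq\nu(B).
$$

Take $k$ in the subsequence so large that $\|\Pi_l(v_k-v)\|_\infty\leq\eta/2$ and $2\kappa_p^p\mu_k(B)\leq2\kappa_p^p\mu(B)+\eta$. Let $G=U_kx$, where $x$ is a standard Gaussian vector in $H_k^0$. Then $\Pi_lG=0$, $\E G^2=v_k$ and
$$
\E\|G\|_p^p=\kappa_p^p\|v_k\|_r^r\leq\kappa_p^p\,\mu_k(B).
$$
So $\|G\|_p^p\leq2\kappa_p^p\mu_k(B)$ with probability at least $1/2$.

For a dyadic interval $A$ of length $2^{-l}$, the integral $\int_AG^2$ is a positive semidefinite quadratic form in $x$. Its norm is at most $\zeta^2$ and its trace is at most $b$, so its variance is at most $2\zeta^2b$. If $\zeta$ was chosen small enough in terms of $l$, $b$ and $\eta$, Chebyshev's inequality shows that $\|\Pi_l(G^2-v_k)\|_\infty\leq\eta/2$ with probability greater than $1/2$. Any value of $G$ for which both events occur is the required vector.
\end{proof}

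\begin{theorem}\label{thm: copy}
If there is a localized system in $W$, then there is $T\in\L(L_p,W)$ such that $x\mapsto\one_{\Omega_0}Tx$ is an isomorphic embedding.
\end{theorem}

\begin{proof}
Since $0\neq\alpha\leq\mu$, the Radon--Nikod\'ym theorem gives a Borel set $B_\Delta$ and a constant $C$ such that $\alpha(B_\Delta)>0$ and $\mu\leq C\alpha$ on $B_\Delta$. Since $\alpha$ has no atoms, we can halve this set repeatedly. We obtain Borel sets $(B_J)_{J\in\D}$, nested and disjoint in the same way as the cylinders, with $\alpha(B_J)=\alpha(B_\Delta)|J|$. Enumerate $\D$ as $J_1,J_2,\dots$, and write $B_j=B_{J_j}$. Let $\eta>0$ be small, and put $\eta_j=\eta\,2^{-j}|J_j|^{1/p}$.

We choose $l_1<l_2<\cdots$ and $w_j\in W$ inductively. First take $l_j$ so large that $\Pi_{l_j}$ changes $\nu(B_j)$ and $a\one_{\{\tau\in B_j\}}$ very little in $L_r$. Then take $w_j$ from Lemma~\ref{lemma: vector}, applied to $B_j$ and $l_j$ with a very small error. We also require $l_{j+1}$ to be so large that $d_j=\Pi_{l_{j+1}}w_j$ is very close to $w_j$ in $L_p$, and hence $d_j^2$ is very close to $w_j^2$ in $L_r$. In this way we arrange that $\Pi_{l_j}d_j=0$,
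$$
\|w_j-d_j\|_p\leq\eta_j,\qquad\|d_j\|_p^p\leq3\kappa_p^p\,\mu(B_j),
$$
and
\begin{equation}\label{eq: sandwich}
\tfrac12\,a\one_{\{\tau\in B_j\}}-\rho_j\leq\Pi_{l_j}(d_j^2)\leq\nu(B_j)+\rho_j
\end{equation}
for some $\rho_j\geq0$ with $\|\rho_j\|_r\leq\eta_j^2$. Both $(d_j)$ and $(\one_{\Omega_0}d_j)$ are martingale difference sequences, since $\Omega_0$ is a dyadic interval.

Let $(c_j)$ be finitely supported, with $\|(\sum c_j^2\one_{J_j})^{1/2}\|_p=1$. Then $|c_j|\leq|J_j|^{-1/p}$, so
$$
\Big\|\sum c_j(w_j-d_j)\Big\|_p\leq\eta,\qquad\Big\|\sum c_j^2\rho_j\Big\|_r\leq\eta^2 .
$$
The function $h=\sum c_j^2\one_{B_j}$ satisfies $\int h^r\,d\alpha=\alpha(B_\Delta)$ and $\int h^r\,d\mu\leq C\alpha(B_\Delta)$. By \eqref{eq: control}, and because $r\geq1$, both
$$
\Big\|\sum c_j^2\,\nu(B_j)\Big\|_r^r\qquad\text{and}\qquad\sum|c_j|^p\mu(B_j)
$$
are at most $\int h^r\,d\mu$. So \eqref{eq: Bur} and \eqref{eq: sandwich} bound $\|\sum c_jw_j\|_p$ by a constant independent of $(c_j)$.

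On the other hand, $\sum c_j^2\,a\one_{\{\tau\in B_j\}}=a\cdot(h\circ\tau)$ is supported in $\Omega_0$ and has $L_r$-norm $\alpha(B_\Delta)^{1/r}$. By \eqref{eq: sandwich},
$$
\Big\|\one_{\Omega_0}\sum c_j^2\,\Pi_{l_j}(d_j^2)\Big\|_r\geq\tfrac12\,\alpha(B_\Delta)^{1/r}-\eta^2 .
$$
If $\eta$ is small enough, \eqref{eq: Bur} now bounds $\|\one_{\Omega_0}\sum c_jw_j\|_p$ from below by a positive constant independent of $(c_j)$. By Paley's inequality, the operator defined by $Th_{J_j}=w_j$ has the required properties.
\end{proof}

\section{About the uniform structure of $L_p$}\label{Sec: Uniform}

Combining the two previous sections, we obtain the factorization theorem.

\begin{theorem}\label{thm: factorization}
Let $2<p<\infty$, let $E$ and $F$ be subspaces of $L_p$, and let $R\in\L(E,F)$. Suppose that the diagram
$$
\xymatrix{
L_p\ar[r]^{id}\ar[d]_{f}& L_p\\
E\ar[r]^R & F\ar[u]_{g}
}
$$
commutes for some coarse Lipschitz maps $f$ and $g$. More generally, suppose only that $f\colon L_p\to E$ is coarse Lipschitz and that $R\circ f$ is a coarse Lipschitz embedding. Then there are $U\in\L(L_p,E)$ and $V\in\L(F,L_p)$ with $V\circ R\circ U=id_{L_p}$.
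\end{theorem}

\begin{proof}
For $x\in E$, let $jx\in L_p$ be equal to $(Rx)(2\omega)$ on $\Omega_0$ and to $x(2\omega-1)$ elsewhere. Then $j$ is an isomorphism of $E$ onto a subspace $W$ of $L_p$, and $\|\one_{\Omega_0}jx\|_p=2^{-1/p}\|Rx\|_p$. So Theorem~\ref{thm: system} applies to $j\circ f$. Let $T$ be given by Theorem~\ref{thm: copy}, and put $U_0=j^{-1}T$. Then $RU_0$ is an isomorphic embedding.

By Theorem~\ref{thm: JMST}, there are a subspace $Y$ of the range of $RU_0$, a projection $P$ of $L_p$ onto $Y$, and an isomorphism $S\colon L_p\to Y$. We take $U=U_0(RU_0)^{-1}S$ and $V=S^{-1}P|_F$.
\end{proof}

Taking $R$ to be an identity operator, we get the following.

\begin{corollary}\label{coro: embedding}
Let $2<p<\infty$ and let $E$ be a subspace of $L_p$. If there is a coarse Lipschitz embedding of $L_p$ into $E$, then $E$ has a complemented subspace isomorphic to $L_p$.
\end{corollary}

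For instance, when $p>2$ there is no coarse Lipschitz embedding of $L_p$ into $\ell_p(\ell_2)$, or into any of the spaces $R^p_\alpha$ of \cite{BRS}, since these spaces contain no copy of $L_p$. We now reach our main result.

\begin{theorem}\label{thm: uniform}
Let $2<p<\infty$. Every Banach space which is coarsely equivalent to $L_p$ is linearly isomorphic to $L_p$. In particular, $L_p$ is determined by its uniform structure.
\end{theorem}

\begin{proof}
Let $E$ be such a space. By Theorem~\ref{thm: Ribe}, we may suppose that $E$ is a complemented subspace of $L_p$. By Corollary~\ref{coro: embedding}, $L_p$ is isomorphic to a complemented subspace of $E$. Since $L_p$ is isomorphic to $\ell_p(L_p)$, Pe{\l}czy\'nski's decomposition method shows that $E$ is isomorphic to $L_p$.
\end{proof}

The restriction on $p$ in Theorem~\ref{thm: factorization} is not a defect of the proof.

\begin{example}
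For $1\leq p<2$, there is a coarse Lipschitz embedding of $L_p$ into a subspace of $L_p$ which contains no copy of $L_p$.
\end{example}

\begin{proof}
For $j\geq0$, let $E_j$ be $L_2$ with the equivalent norm $(\|x\|_p^p+4^{-jp}\|x\|_2^p)^{1/p}$. Each $E_j$ embeds isometrically in $L_p$, and hence so does $E=(\sum E_j)_p$. By a gliding hump argument, every infinite-dimensional subspace of $E$ contains $\ell_2$ or $\ell_p$. As $L_p$ contains $\ell_q$ for $p<q<2$, it does not embed linearly in $E$.

Let $\chi_j(t)$ be the point of $[-2^j,2^j]$ nearest to $t$, and put $\varphi_0=\chi_0$ and $\varphi_j=\chi_j-\chi_{j-1}$. The numbers $|\varphi_j(t)-\varphi_j(t')|$ add up to $|t-t'|$, and the largest of them is at least $|t-t'|/8$. Also, $|\varphi_j|\leq2^j$. So the map $f(x)=(\varphi_j\circ x)_j$ satisfies
$$
\tfrac18\|x-y\|_p\leq\|f(x)-f(y)\|_E\leq\|x-y\|_p+4 .\qedhere
$$
\end{proof}

The space $E$ in this example is not claimed to be complemented. The example therefore does not decide whether Theorem~\ref{thm: uniform} holds for $1<p<2$, and we leave that question open.

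\section{About nonseparable $L_p$-spaces}\label{Sec: Nonseparable}

Our construction starts from a path of shifts, in the spirit of the Lipschitz isomorphisms of Ives and Preiss \cite{IP}. It then transfers a Lipschitz isomorphism to a smaller space by controlling its displacement. A transfer of this type, with a Lipschitz-free space, is used in \cite{OAI}. What is new here is that the displacement is sparse, which allows us to stay inside $L_p$.

Write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$.

\begin{lemma}\label{lemma: path}
There are a constant $C$ and norm-preserving (nonlinear) bijections $T_\theta\colon\ell_p(\N_0)\to\ell_p(\N)$, $\theta\geq1$, such that $(T_\theta x)_j=x_j$ for $1\leq j\leq\theta-1$ and
$$
\|T_\theta x-T_{\theta'}y\|\leq C\|x-y\|+C|\theta-\theta'|\min\{\|x\|,\|y\|\}.
$$
The inverse maps satisfy the same inequality.
\end{lemma}

\begin{proof}
For $|t|\leq1$ and $v\in\ell_p^2$, let $\rho_t(v)$ be the clockwise rotation of $v$ through the angle $t\pi/2$, rescaled so as to have the same $\ell_p$-norm as $v$. Then $\rho_t^{-1}=\rho_{-t}$ and $\rho_1(v_1,v_2)=(v_2,-v_1)$. The map $(t,v)\mapsto\rho_t(v)$ is positively homogeneous in $v$, and it is Lipschitz when $v$ ranges over the unit sphere. For $n\in\N$, put
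$$
T_nx=(x_1,\dots,x_{n-1},(-1)^{n-1}x_0,x_n,x_{n+1},\dots).
$$
For $0\leq t\leq1$, define $T_{n+t}x$ by applying $\rho_t$ to the coordinates $n$ and $n+1$ of $T_nx$. For $t=1$ this agrees with $T_{n+1}x$, and all the assertions follow.
\end{proof}

\begin{theorem}\label{thm: nonseparable}
Let $2<p<\infty$ and let $\Gamma$ be uncountable. The spaces $L_p([0,1]^\Gamma)$ and $L_p([0,1]^\Gamma)\oplus_p\ell_p(\Gamma)$ are Lipschitz isomorphic but not linearly isomorphic.
\end{theorem}

\begin{proof}
For $x\in\ell_p(\N_0\times\Gamma)$, denote its columns by $x_\gamma\in\ell_p(\N_0)$. Define $H\colon\ell_p(\N_0\times\Gamma)\to\ell_p(\N\times\Gamma)$ by
$$
H(x)_\gamma=T_{\theta_\gamma(x)}x_\gamma,\qquad\theta_\gamma(x)=1+\log\frac{\|x\|}{\|x_\gamma\|},
$$
with $H(x)_\gamma=0$ when $x_\gamma=0$. The map $H$ preserves the norm of every column. So it is a bijection, and its inverse is given by the same formula with $T_\theta^{-1}$ in place of $T_\theta$.

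If $\|x\|\leq\|y\|$ and $x_\gamma,y_\gamma\neq0$, then
$$
|\theta_\gamma(x)-\theta_\gamma(y)|\min\{\|x_\gamma\|,\|y_\gamma\|\}\leq\|x_\gamma-y_\gamma\|+\frac{\|x_\gamma\|}{\|x\|}\,\|x-y\| .
$$
If $x_\gamma$ or $y_\gamma$ is zero, then $\|H(x)_\gamma-H(y)_\gamma\|=\|x_\gamma-y_\gamma\|$. Using Lemma~\ref{lemma: path} and taking the $\ell_p$-norm over $\gamma$, we see that $H$ is Lipschitz. The same argument applies to $H^{-1}$.

Let $\pi x$ be the restriction of $x$ to $\N\times\Gamma$, and consider the displacement $q(x)=H(x)-\pi x$. If the entry $(j,\gamma)$ of $q(x)$ is not zero, then $\theta_\gamma(x)<j+1$, that is, $\|x_\gamma\|>e^{-j}\|x\|$. This happens for at most $e^{jp}$ indices $\gamma$. So the $j$-th row of $q(x)-q(y)$ has at most $2e^{jp}$ nonzero entries.

Put $\lambda_j=(2e^{jp})^{-1/2}$. Let $W$ be the space of those $u\in\ell_p(\N\times\Gamma)$ whose rows $u^j$ satisfy
$$
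\|u\|_W^p=\sum_{j\geq1}\max\{\|u^j\|_p,\lambda_j\|u^j\|_2\}^p<\infty .
$$
By the bound on the number of nonzero entries, $\|q(x)-q(y)\|_W=\|q(x)-q(y)\|_p$. Since $q(0)=0$, it follows that $q$ is a Lipschitz map from $\ell_p(\N_0\times\Gamma)$ into $W$.

Identify $\ell_p(\Gamma)\oplus_pW$ with $\{x:\pi x\in W\}$. The identities
$$
H(x)=\pi x+q(x),\qquad\pi H^{-1}(u)=u-q(H^{-1}(u))
$$
and the inequality $\|\cdot\|_p\leq\|\cdot\|_W$ show that $H$ restricts to a Lipschitz isomorphism of $\ell_p(\Gamma)\oplus_pW$ onto $W$.

A symmetric three-valued variable supported on a set of measure $\delta$ has $\|\xi\|_2/\|\xi\|_p=\delta^{1/2-1/p}$, so every ratio $\lambda_j$ can be attained. By Theorem~\ref{thm: Rosenthal}, $W$ is therefore isomorphic to a complemented subspace of $\ell_p(L_p([0,1]^\Gamma))$, and this space is isometric to $L_p([0,1]^\Gamma)$. Thus $L_p([0,1]^\Gamma)$ is isomorphic to $W\oplus Y$ for some $Y$, and it is Lipschitz isomorphic to $\ell_p(\Gamma)\oplus W\oplus Y$.

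Finally, we recall why $\ell_p(\Gamma)$ does not embed in $L_p$ of a finite measure (see \cite{ER}). If $T$ is an operator between these spaces, then $T$ is compact as an operator into $L_2$, by Pitt's theorem. So $Te_\gamma=0$ for all but countably many $\gamma$, and $T$ is not injective.
\end{proof}

\begin{remark}
Let $\A$ be the operator ideal of those operators which factor through $L_p$ of a finite measure. The proof shows that $id_{\ell_p(\Gamma)}$ belongs to $\Lip_0\circ\A\circ\Lip_0$ but not to $\A$. In the terminology of \cite{AT}, the first ideal does not extend the second one, even for operators between uniformly convex spaces. Theorem~\ref{thm: nonseparable} does not decide whether two separable reflexive spaces which are Lipschitz isomorphic must be isomorphic.
\end{remark}

\end{document}
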